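\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\maps}{\mathcal L}
\newcommand{\ball}{\mathcal B}

\title{A structural incidence theorem for projective maps on Cartesian products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study projective maps whose graphs contain at least $\alpha N$ points of an $N\times N$ Cartesian product over $\CC$.
We prove that, in every set of such maps, a fraction that is polynomial in $\alpha$ is concurrent.
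The number of maps is arbitrary and the bound does not depend on $N$.
Thus, Solymosi's conjecture on rich lines in general position, which is false for lines, holds for projective maps in every dimension.
We deduce that the convolution norm of a probability measure on $\GL_d(\CC)$ is at most a constant times a fixed power of the largest mass of a Borel coset.

Our approach uses heights to bound an operator norm that controls energies of all orders.
\end{abstract}

\section{Introduction}

The Szemer\'edi--Trotter theorem \cite{ST} limits the number of lines that contain many points of a Cartesian product.
A long sequence of works asks what such lines must look like.
The answers are closely tied to the sum-product problem and to growth in groups.
However, most of them say nothing when the number of lines is very small compared to the product.

Let $A$ and $B$ be sets of size $N$.
A map is \emph{$\alpha$-rich} if its graph contains at least $\alpha N$ points of $A\times B$.
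The first structural result about rich lines is from \cite{Elekes97}.

\begin{theorem}\label{th:Elekes}{\bf (Elekes)}
There exists a constant $C$ with the following property.
Among any $N$ lines that are $\alpha$-rich in an $N\times N$ product of real sets, $\Omega(\alpha^CN)$ are parallel or $\Omega(\alpha^CN)$ are concurrent.
\end{theorem}

Solymosi conjectured that the number of $\alpha$-rich lines with no two parallel and no three concurrent is bounded in terms of $\alpha$ alone \cite[Conjecture 3.10]{Elekes02}.
After progress in \cite{BC,ABCP}, Murphy \cite{Murphy} proved the upper bound $N^{O_\alpha(1/\log\log N)}$ and disproved the conjecture.
His counterexamples come from the amenability of the affine group.

The group of projective maps is not amenable, so the problem survives there.
We say that projective maps of $\PP^{d-1}(\CC)$ are \emph{concurrent} if they all send one subspace $V\subset\CC^d$, with $0<\dim V<d$, to the same subspace $W$.
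When $d=2$, the graphs are hyperbolas and lines, and concurrency means that they have a common point in $\PP^1\times\PP^1$.
In particular, all lines are concurrent at $(\infty,\infty)$.
Any two maps are concurrent, and a set is in \emph{general position} if no three of its maps are.
We consider the following questions.
\begin{itemize}
\item Is the number of $\alpha$-rich projective maps in general position bounded in terms of $\alpha$ alone?
\item If so, is the bound polynomial in $1/\alpha$?
\item Does a projective version of Theorem \ref{th:Elekes} hold for any number of maps?
\end{itemize}

Elekes and Kir\'aly \cite{EK} studied sets of about $N$ rich M\"obius maps, and Solymosi and Tardos \cite{SolTar} bounded the total number of rich M\"obius maps.
For smaller sets, one can apply a product theorem to repeated compositions, as in works of Bourgain \cite{Bourgain}, Murphy \cite{MurphyAction}, and Shkredov \cite{Shkredov}.
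This gives a power saving for $N^\varepsilon$ maps, with an exponent that tends to zero with $\varepsilon$.

The closest earlier results are Breuillard's uniform Tits alternative \cite{BrTits} and the uniform spectral gap of Becker and Breuillard \cite{BB}.
These do not depend on $N$.
In our setting they save a constant factor over the trivial incidence bound, which settles the first question when $\alpha$ is close to one.
To our knowledge, all three questions were open for general $\alpha$.

\parag{Our structural results.}
We answer the three questions in the affirmative.
For a set $\maps$ of projective maps, let $I(A\times B,\maps)$ be the number of pairs $(a,g)\in A\times\maps$ with $ga\in B$.
Throughout, $d\ge2$ is fixed and implicit constants depend only on $d$.

\begin{theorem}\label{th:Main}
There exists $c=c(d)>0$ with the following property.
Let $A,B\subset\PP^{d-1}(\CC)$ be finite.
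Let $\maps$ be a finite set of projective maps, at most $M$ of which are concurrent.
Then
\[ I(A\times B,\maps)=O\left(|A|^{1/2}|B|^{1/2}|\maps|^{1-c}M^{c}\right). \]
\end{theorem}

When $|A|=|B|=N$ and every map is $\alpha$-rich, the left side is at least $\alpha N|\maps|$, and $N$ cancels.

\begin{corollary}\label{co:Rich}
Every finite set $\maps$ of $\alpha$-rich projective maps contains $\Omega(\alpha^{1/c}|\maps|)$ concurrent maps.
In particular, a set of $\alpha$-rich maps in general position has size $O(\alpha^{-1/c})$.
\end{corollary}

A polynomial dependence on $\alpha$ is necessary.
Indeed, any $k$ maps are $(1/k)$-rich when $B$ contains their images of a fixed set of $N/k$ points of $A$.
The exponent that we obtain is very small, and we do not determine the best one.
For the proof of Theorem \ref{th:Main}, see Section \ref{sec:Main}.

\parag{Energy.}
For a finite subset $\maps$ of a group, set
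\[ E_k(\maps)=\left|\left\{(g_1,\ldots,g_{2k})\in\maps^{2k}\ :\ g_1^{-1}g_2\cdots g_{2k-1}^{-1}g_{2k}=1\right\}\right|. \]
When lines are viewed as affine maps, $E_2$ is the \emph{line energy}.
Sheffer and Silier \cite{SS} find structure in a Cartesian product in two steps.
Many incidences force a large line energy, by a bound of Rudnev and Shkredov \cite{RS}.
A large energy forces a parallel or concurrent family, by a bound of Petridis, Roche-Newton, Rudnev, and Warren \cite{PRRW}.

Our proof has a similar two-step shape.
Passing from incidences to $E_2$ costs a power of $N$, so we work instead with an operator norm that controls every $E_k$.
To bound the norm, we move to a number field and show that a bounded random composition of our maps almost always increases the height of a given point.
The first map may decrease the height, by an amount comparable to the size of the maps.
The next $n$ maps then gain about $\sqrt n$ times that size.
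Sorting the maps into clusters makes the two sizes comparable.
The use of heights and of the height gap theorem is due to Breuillard \cite{BrTits,BrGap}, and it is also central in \cite{BB}.

\parag{Additional results.}
Regard $G=\GL_d(\CC)$ as a discrete group.
A \emph{Borel coset} is a set $\{g\in G: gF=F'\}$, where $F$ and $F'$ are complete flags.
For a measure $\mu$ on $G$, let $\gamma(\mu)$ be the largest mass of a Borel coset, and let $\|\mu\|_G$ be the norm of convolution by $\mu$ on $\ell^2(G)$.
Kesten's theorem \cite{Kesten} says that amenability is the only reason for this norm to equal one.
In $G$, it is also the only reason for the norm to be large.

\begin{theorem}\label{th:Regular}
There exists $c=c(d)>0$ such that every finitely supported probability measure $\mu$ on $G=\GL_d(\CC)$ satisfies
\[ \gamma(\mu)\le\|\mu\|_G=O(\gamma(\mu)^c). \]
\end{theorem}

\begin{corollary}\label{co:Growth}
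There exists $c=c(d)>0$ with the following property.
Let $\maps\subset G$ be a finite nonempty set with at most $M\le|\maps|$ elements in each Borel coset, and set $\Lambda=c(|\maps|/M)^c$.
Then every $k\ge1$ and every finite $Y\subset G$ satisfy
\[ E_k(\maps)\le|\maps|^{2k}\Lambda^{-k},\qquad |\maps Y|\ge\Lambda|Y|,\qquad |\maps^k|\ge\Lambda^k. \]
\end{corollary}

The product theorems of \cite{BGT,PS} concern the case where $|Y|$ is comparable to $|\maps|$, while here $Y$ is arbitrary.
Lower bounds for $|\maps^k|$ with an exponent that is linear in $k$ were known for free groups \cite{Safin} and hyperbolic groups \cite{DS}.

We also obtain a sum-product estimate with no restriction on the sizes of the sets.

\begin{corollary}\label{co:Inverse}
There exists an absolute constant $c>0$ such that all finite $A\subset\CC\setminus\{0\}$ and $B\subset\CC$ satisfy
\[ |A+B|\cdot|A^{-1}+B|=\Omega\left(|A|^2|B|^{c}\right). \]
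\end{corollary}

For real sets, the method of Elekes, Nathanson, and Ruzsa \cite{ENR} gives $\Omega(|A|^{3/2}|B|)$, which is trivial when $|A|\ge|B|^2$.
The analogous statement with $AB$ in place of $A^{-1}+B$ is false, again by amenability.
We prove the additional results in Section \ref{sec:Growth}.

\section{Preliminaries}\label{sec:Prelim}

This section fixes notation and collects the results that we quote.
We write $m=d^2$, and $\Mat_d$ is the space of $d\times d$ matrices.

\parag{Spaces of norms.}
Let $K\subset\CC$ be a number field.
For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\QQ_v$, and set $\lambda_v=[K_v:\QQ_v]/[K:\QQ]$.
The archimedean weights $\lambda_v$ sum to one, and the product formula states that $\sum_v\lambda_v\log|a|_v=0$ for $a\in K\setminus\{0\}$.

We consider Euclidean or Hermitian norms on $K_v^d$ when $v$ is archimedean, and ultrametric norms otherwise.
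We write $|p|_x$ for the length of a vector $p$ in the norm $x$.
In the ultrametric case, a basis $b_1,\ldots,b_d$ is \emph{orthogonal} if $|\sum_i\xi_ib_i|_x=\max_i|\xi_i|_v|b_i|_x$ always holds.
In both cases, any two norms have a common orthogonal basis \cite{GI}.

Let $X_v$ be the set of norms whose orthogonal bases satisfy $\prod_i|b_i|_x=|\det(b_1,\ldots,b_d)|_v$.
It contains the standard norm $o_v$.
For $x,y\in X_v$ with a common orthogonal basis, set
\[ \delta_v(x,y)=\Big(\sum_i\log^2\frac{|b_i|_y}{|b_i|_x}\Big)^{1/2}. \]
Then $(X_v,\delta_v)$ is the symmetric space or the Bruhat--Tits building of $\SL_d(K_v)$.
It is a complete CAT(0) space \cite{BH,BT}, and the group acts on it by isometries via $|p|_{gx}=|g^{-1}p|_x$.

For a matrix $a$, set $\|a\|_{x,y}=\max_{p\ne0}|ap|_y/|p|_x$.
The $d$ logarithms in the definition of $\delta_v$ sum to zero.
Thus, every $g\in\SL_d(K_v)$ and $p\neq0$ satisfy
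\begin{gather}
0\le\log\|g\|_{x,y}\le\delta_v(gx,y)\le d\log\|g\|_{x,y},\label{eq:NormDist}\\
\log|gp|_y\ge\log|p|_x-\delta_v(gx,y).\label{eq:Lipschitz}
\end{gather}

Let $X$ be the set of families $x=(x_v)$ with $x_v\in X_v$ and $x_v=o_v$ for all but finitely many $v$.
The group $\SL_d(K)$ acts on $X$.
When the place is clear, we write $x$ for $x_v$.
We set
\[ \delta(x,y)=\sum_v\lambda_v\delta_v(x,y),\qquad H_x(p)=\sum_v\lambda_v\log|p|_{x_v}. \]
By the product formula, the \emph{height} $H_x$ is a function on $\PP^{d-1}(K)$.

\parag{Barycenters.}
A random point $P\in X_v$ with finitely many values has a barycenter $b$, and taking barycenters commutes with isometries.
By \cite[Proposition 4.4 and Theorem 6.2]{Sturm}, every $z\in X_v$ satisfies
\begin{equation}\label{eq:Bary}
\EE\,\delta_v(P,z)\ge\delta_v(b,z),\qquad \EE\,\delta_v(P,z)^2\ge\delta_v(b,z)^2+\EE\,\delta_v(P,b)^2.
\end{equation}

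\parag{Solvable groups and the height gap.}
The first of the following results is classical \cite{Wehrfritz}, and the second is from \cite{BrGap}.

\begin{theorem}\label{th:Jordan}{\bf (Jordan, Mal'cev, and Platonov)}
There exists an integer $J=J(d)$ such that every virtually solvable subgroup of $\GL_d(\CC)$ has a triangularizable subgroup of index at most $J$.
\end{theorem}

\begin{theorem}\label{th:Gap}{\bf (Breuillard)}
There exists $\varepsilon=\varepsilon(d)>0$, independent of $K$, with the following property.
If a finite set $F\subset\SL_d(K)$ contains the identity and generates a group that is not virtually solvable, then
\[ \lim_{k\to\infty}\frac1k\sum_v\lambda_v\log\max_{f\in F^k}\|f\|_{o_v,o_v}\ge\varepsilon. \]
\end{theorem}

\section{Energies}\label{sec:Energies}

In this section we introduce the norm that controls the energies.
A \emph{measure} on a group is a nonnegative function with finite support.
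We write $|\mu|$ for the total mass, $\mu\nu$ for the convolution, and $\check\mu(g)=\mu(g^{-1})$.
A measure is \emph{symmetric} if $\check\mu=\mu$.

\parag{Operator norms.}
When the group acts on a set $Z$, let $\|\mu\|_Z$ be the norm on $\ell^2(Z)$ of
\[ T_\mu f(p)=\sum_g\mu(g)f(g^{-1}p). \]
This norm is subadditive, submultiplicative, monotone in $\mu$, and at most $|\mu|$.
The adjoint of $T_\mu$ is $T_{\check\mu}$.
Thus $\|\check\mu\mu\|_Z=\|\mu\|_Z^2$, and $\|\mu^k\|_Z=\|\mu\|_Z^k$ for symmetric $\mu$.
If $\mu$ is the uniform probability measure on a subset $\maps$ of a group $\Gamma$, and $A,B\subset Z$, then
\begin{align}
I(A\times B,\maps)&=|\maps|\langle T_\mu1_A,1_B\rangle\le|\maps|\,\|\mu\|_Z\,|A|^{1/2}|B|^{1/2},\label{eq:IncNorm}\\
E_k(\maps)&=|\maps|^{2k}(\check\mu\mu)^k(1)\le|\maps|^{2k}\|\mu\|_\Gamma^{2k}.\label{eq:EnergyNorm}
\end{align}

The next two lemmas are standard.
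The second is a case of Herz's majorization principle.

\begin{lemma}\label{le:Uphill}
Let $\omega$ be symmetric with $|\omega|\le1$, and let $H$ be a real function on $Z$.
If $\omega\{g:H(gp)\le H(p)\}\le\theta$ for every $p\in Z$, then $\|\omega\|_Z\le2\sqrt\theta$.
\end{lemma}
\begin{proof}
It suffices to bound $\langle T_\omega f,f\rangle=\sum_{p,g}\omega(g)f(p)f(gp)$ for $f\ge0$.
The involution $(p,g)\mapsto(gp,g^{-1})$ shows that the terms with $H(gp)\le H(p)$ make up at least half of this sum.
Over these terms, $\sum\omega(g)f(p)^2\le\theta\|f\|^2$ and $\sum\omega(g)f(gp)^2\le\|f\|^2$.
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{le:Herz}
If $\Gamma$ acts on a nonempty set $Z$, then $\|\mu\|_\Gamma\le\|\mu\|_Z$ for every measure $\mu$ on $\Gamma$.
\end{lemma}
\begin{proof}
Fix $p_0\in Z$.
For $f\in\ell^2(\Gamma)$, let $f^\sharp(p)$ be the $\ell^2$ norm of $f$ on $\{g:gp_0=p\}$.
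Then $\|f^\sharp\|=\|f\|$, and the triangle inequality gives $(T_\mu f)^\sharp\le T_\mu f^\sharp$.
\end{proof}

\parag{Two kinds of concentration.}
For a measure $\mu$ on $\GL_d(\CC)$, let $\beta(\mu)$ be the largest mass of a concurrent set.
Let $\eta(\mu)$ be the largest mass of a proper linear subspace of $\Mat_d(\CC)$.
The following is a quantitative form of the escape argument of Eskin, Mozes, and Oh \cite{EMO}.

\begin{lemma}\label{le:Escape}
Every probability measure $\mu$ on $\GL_d(\CC)$ satisfies $\eta(\mu^{m-1})\le2\beta(\mu)^{2^{-(m-1)}}$.
\end{lemma}
\begin{proof}
For $0\le j<m$, let $\eta_j$ be the maximum of $\mu^j(E)$ over subspaces $E\subset\Mat_d(\CC)$ of dimension at most $j$.
Then $\eta_0=0$.
Consider $j\ge1$ and such a subspace $E$ with $\mu^j(E)>0$.
Since $E$ contains an invertible matrix, it is not a left ideal.
Hence $\{a:aE\subset E\}$ is a proper subalgebra of $\Mat_d(\CC)$.
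By Burnside's theorem, this algebra preserves a subspace $W$ with $0<\dim W<d$.

Let $g,g'$ be independent with law $\mu$.
The Cauchy--Schwarz inequality gives
\[ \mu^j(E)^2\le\EE\,\mu^{j-1}(g^{-1}E\cap g'^{-1}E). \]
If $g^{-1}E=g'^{-1}E$ then $g(g'^{-1}W)=W$, which has probability at most $\beta(\mu)$.
Otherwise, the intersection has dimension at most $j-1$.
Thus $\eta_j^2\le\eta_{j-1}+\beta(\mu)$, and induction gives $\eta_j\le2\beta(\mu)^{2^{-j}}$.
\end{proof}

\section{Generic tuples of maps}\label{sec:Tuples}

In this section we study how a bounded number of maps change heights.
We fix a number field $K$, and no constant depends on it.
Set $r=4dJm$, with $J$ as in Theorem \ref{th:Jordan}.
A tuple $U\in\SL_d(K)^r$ is \emph{generic} if every $m$ of its entries form a basis of $\Mat_d(K)$.
For $x,y\in X$ we define
\[ \ball(x,y,t)=\{g\in\SL_d(K):\delta(gx,y)\le t\}. \]
The inverses of these matrices form $\ball(y,x,t)$.
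The \emph{radius} of $U$ is
\[ R(U)=\inf_{x,y\in X}\ \max_{u\in U}\ \delta(ux,y). \]

\begin{lemma}\label{le:Cramer}
Let $u_1,\ldots,u_m\in\ball(x,y,t)$ be a basis of $\Mat_d(K)$.
There exist $e_v\ge0$ with $\sum_v\lambda_ve_v=O(t+1)$ and the following property.
If $\Phi$ is a seminorm on $\Mat_d(K_v)$, ultrametric when $v$ is finite, then every matrix $a$ satisfies
\[ \Phi(a)\le\exp(e_v)\,\|a\|_{x,y}\,\max_i\Phi(u_i). \]
\end{lemma}
\begin{proof}
Let $c_v=m!$ for archimedean $v$, and $c_v=1$ otherwise.
Viewing matrices as vectors of length $m$, we claim that
\begin{equation}\label{eq:Hadamard}
|\det(a_1,\ldots,a_m)|_v\le c_v\prod_i\|a_i\|_{x,y}.
\end{equation}
Let the columns $b_j$ of $P$ and the columns $b_k'$ of $Q$ be orthogonal bases for $x_v$ and $y_v$.
Entry $(k,j)$ of $Q^{-1}aP$ has absolute value at most $\|a\|_{x,y}|b_j|_x/|b_k'|_y$.
By the definition of $X_v$, the product of the $m$ ratios $|b_j|_x/|b_k'|_y$ is $|\det P/\det Q|_v^d$.
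The linear map $a\mapsto Q^{-1}aP$ has determinant $(\det P/\det Q)^d$.
Expanding the determinant of the matrices $Q^{-1}a_iP$ thus gives \eqref{eq:Hadamard}.

Let $\Delta=\det(u_1,\ldots,u_m)\in K\setminus\{0\}$, and set
\[ e_v=\log\Big(c_v^2\,|\Delta|_v^{-1}\prod_i\|u_i\|_{x,y}\Big). \]
Then $e_v\ge0$ by \eqref{eq:Hadamard}.
The product formula and \eqref{eq:NormDist} give $\sum_v\lambda_ve_v\le2\log m!+mt$.
Write $a=\sum_i\xi_iu_i$.
By Cramer's rule, \eqref{eq:Hadamard}, and $\|u_i\|_{x,y}\ge1$, we have $|\xi_i|_v\le c_v^{-1}\exp(e_v)\|a\|_{x,y}$.
The triangle inequality for $\Phi$ loses a factor of at most $c_v$.
\end{proof}

\parag{Most tuples have a large radius.}
The next lemma passes from the masses of balls to the radius of a random tuple.

\begin{lemma}\label{le:Radius}
Let $s\ge0$, and let $\kappa$ be a measure on $\SL_d(K)$ with $|\kappa|\le1$ and $\eta(\kappa)\le\theta$.
\\
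(a) The tuples that are not generic have $\kappa^{\otimes r}$-mass $O(\theta)$.
\\
(b) Assume also that $\kappa(\ball(x,y,t))\le\theta$ for all $x,y\in X$ and $t<s$.
Then, outside a set of $\kappa^{\otimes r}$-mass $O(\theta)$, every tuple satisfies $R(U)=\Omega(s+1)$.
\end{lemma}
\begin{proof}
Among $m$ dependent matrices, one lies in the span of those before it.
A union bound gives (a).

We next show that every generic $U=(u_1,\ldots,u_r)$ has $R(U)=\Omega(1)$.
Set $F=\{u_1^{-1}u_i:1\le i\le r\}$.
If $F$ generates a virtually solvable group, Theorem \ref{th:Jordan} provides a line $V\subset\CC^d$ such that $u_iV$ takes at most $J$ values.
Then $m$ of the $u_i$ send $V$ to the same line, so they do not span $\Mat_d$.
This is impossible, so Theorem \ref{th:Gap} applies to $F$.
For $x,y\in X$ and $f\in F^k$, we have
\[ \log\|f\|_{o_v,o_v}\le\delta_v(fo_v,o_v)\le2\delta_v(o_v,x_v)+k\sum_i\delta_v(u_ix,u_1x). \]
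Summing over $v$ gives $\varepsilon\le\sum_i\delta(u_ix,u_1x)\le2r\max_i\delta(u_ix,y)$.
That is, $R(U)\ge\varepsilon/(2r)$.

Now let $u_1,\ldots,u_m$ be a basis that lies in both $\ball(x,y,t)$ and $\ball(x',y',t)$, and let $g\in\ball(x',y',t)$.
We apply Lemma \ref{le:Cramer} to the second ball, with $\Phi=\|\cdot\|_{x,y}$.
At every place,
\[ \log\|g\|_{x,y}\le e_v+\log\|g\|_{x',y'}+\sum_i\log\|u_i\|_{x,y}. \]
Summing over $v$ and using \eqref{eq:NormDist}, we get a constant $C_1=C_1(d)$ with
\begin{equation}\label{eq:Rigid}
\ball(x',y',t)\subset\ball(x,y,C_1(t+1)).
\end{equation}

Set $t=s/(2C_1)-1$.
If $t\le0$ then $s=O(1)$ and we are done.
Otherwise, fix a basis $u_1,\ldots,u_m$ that extends to a tuple of radius smaller than $t$, and fix a ball $\ball(x,y,t)$ that contains this basis.
By \eqref{eq:Rigid}, every such extension has $u_r\in\ball(x,y,s/2)$.
Hence the generic tuples with $R(U)<t$ have mass at most $\theta$.
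The other generic tuples have $R(U)\ge\max\{t,\varepsilon/(2r)\}=\Omega(s+1)$.
\end{proof}

\parag{The first map.}
A map $w$ can decrease the height of a point that is badly aligned with it.
A random entry of a generic tuple destroys most of this alignment.
Finite sets play a similar role at a single place in the work of Abels, Margulis, and Soifer \cite{AMS}.

\begin{lemma}\label{le:First}
Let $U$ be a generic tuple with entries in $\ball(x,y,t)$.
Then every $w\in\SL_d(K)$, $z\in X$, and $p\in\PP^{d-1}(K)$ satisfy
\[ \frac1r\sum_{u\in U}H_z(wup)\ge H_x(p)+\frac{\delta(wy,z)}{2d}-O(t+1). \]
\end{lemma}
\begin{proof}
Fix a vector that represents $p$, and fix a place $v$.
Let $\bar e_v$ be the sum of the numbers $e_v$ of Lemma \ref{le:Cramer} over all choices of $m$ entries of $U$.
Then $\sum_v\lambda_v\bar e_v=O(t+1)$.

Consider the seminorm $\Phi(a)=|wap|_z$.
Choose a vector $b\ne0$ with $|wb|_z=\|w\|_{y,z}|b|_y$ and a functional $\varphi\ne0$ whose norm with respect to $x_v$ is attained at $p$.
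The rank one matrix $a=b\varphi$ satisfies $\Phi(a)=\|a\|_{x,y}\|w\|_{y,z}|p|_x$.
By Lemma \ref{le:Cramer} and \eqref{eq:NormDist}, among any $m$ entries of $U$ there is one with
\[ \log|wup|_z\ge\log|p|_x+\delta_v(wy,z)/d-\bar e_v. \]
Thus, this fails for at most a fraction $m/r\le1/(4d)$ of the entries.
By \eqref{eq:Lipschitz}, those entries still satisfy
\[ \log|wup|_z\ge\log|p|_x-\delta_v(wy,z)-\delta_v(ux,y). \]
Since $(1-\frac1{4d})\frac1d-\frac1{4d}\ge\frac1{2d}$, averaging gives
\[ \frac1r\sum_{u\in U}\log|wup|_z\ge\log|p|_x+\frac{\delta_v(wy,z)}{2d}-\bar e_v-\sum_{u\in U}\delta_v(ux,y). \]
We multiply by $\lambda_v$ and sum over $v$.
\end{proof}

\parag{The remaining maps.}
In a CAT(0) space, a random composition spreads at least as fast as a sum of independent vectors.
The tuples in the next lemma need not be related to each other.

\begin{lemma}\label{le:Diffuse}
Let $g_1,\ldots,g_n$ be independent uniform entries of tuples $U_1,\ldots,U_n\in\SL_d(K)^r$.
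Then all $y,z\in X$ satisfy
\[ \EE\,\delta(g_n\cdots g_1y,z)\ge\frac1{4r\sqrt n}\sum_{i=1}^nR(U_i). \]
\end{lemma}
\begin{proof}
Let $R_v(U)=\inf_{x',y'\in X_v}\max_{u\in U}\delta_v(ux',y')$.
At all but finitely many places, the entries of $U$ fix $o_v$.
Choosing nearly optimal pairs at the other places shows that $R(U)\le\sum_v\lambda_vR_v(U)$.
It thus suffices to prove the lemma at one place, with $\delta_v$ and $R_v$.

Set $y_0=y$, and let $y_i\in X_v$ be the barycenter of $g_iy_{i-1}$.
We define
\[ \rho_i=\max_{u\in U_i}\delta_v(uy_{i-1},y_i),\qquad S=\Big(\sum_i\rho_i^2\Big)^{1/2}. \]
Then $S\ge n^{-1/2}\sum_iR_v(U_i)$, and we may assume that $S>0$.

We reveal the maps in the order $g_n,\ldots,g_1$, and set
\[ D_k=\delta_v(g_n\cdots g_{n-k+1}\,y_{n-k},\,z)\qquad(0\le k\le n). \]
Our goal is to show that $\EE D_n\ge S/(4r)$.
By \eqref{eq:Bary}, the sequence $D_k$ is a submartingale.
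Revealing $g_i$ increases the conditional expectation of its square by at least $\rho_i^2/r$, and changes its value by at most $\rho_i\le S$.

If $D_0\ge S$ then we are done.
Otherwise, let $\tau$ be the first $k$ with $D_k\ge S$, or $\tau=n$ if there is no such $k$.
Then $D_\tau\le2S$.
Since $D_\tau<S$ implies $\tau=n$, optional stopping gives $\EE D_\tau^2\ge(S^2/r)\Pr[D_\tau<S]$.
We also have $\EE D_\tau^2\ge S^2\Pr[D_\tau\ge S]$.
Hence $\EE D_\tau^2\ge S^2/(2r)$, and
\[ \EE D_n\ge\EE D_\tau\ge\frac{\EE D_\tau^2}{2S}\ge\frac S{4r}.\qedhere \]
\end{proof}

\section{The main structural result}\label{sec:Main}

In this section we prove Theorem \ref{th:Main}.
We first treat one cluster of maps, followed by maps that are at least as spread out.

\begin{lemma}\label{le:Cluster}
There exist an integer $n=n(d)$ and $c_0=c_0(d)>0$ with the following property.
Let $s\ge0$, and let $\nu,\kappa$ be measures on $\SL_d(K)$ of mass at most one, with $\eta(\nu),\eta(\kappa)\le\theta$.
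Assume that $\nu$ is supported on $\ball(x,y,s+1)$, and that $\kappa(\ball(x',y',t))\le\theta$ for all $x',y'\in X$ and $t<s$.
Then
\[ \|\kappa^n\nu\|_{\PP^{d-1}(K)}=O(\theta^{c_0}). \]
\end{lemma}
\begin{proof}
Fix $p\in\PP^{d-1}(K)$ and $h\in\SL_d(K)$.
Let $\mathcal E$ be the set of $(u,g_1,\ldots,g_n)$ in the support of $\nu\otimes\kappa^{\otimes n}$ that satisfy
\[ H_x(hg_n\cdots g_1up)\le H_x(p), \]
and let $\zeta$ be its mass.
A \emph{box} is a sequence $(U_0,\ldots,U_n)$ of $r$-tuples with $U_0\times\cdots\times U_n\subset\mathcal E$.
As in Erd\H os's box theorem \cite{Erdos}, we apply H\"older's inequality once in each of the $n+1$ coordinates.
Since all total masses are at most one, this shows that the boxes have mass at least $\zeta^{r^{n+1}}$ with respect to $\nu^{\otimes r}\otimes(\kappa^{\otimes r})^{\otimes n}$.

By Lemma \ref{le:Radius}, outside a set of mass $O(n\theta)$, the tuple $U_0$ is generic and $R(U_i)=\Omega(s+1)$ for $1\le i\le n$.
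Suppose that some box has these properties.
We average over its elements, applying Lemma \ref{le:First} with $z=x$ and then Lemma \ref{le:Diffuse} with $z=h^{-1}x$.
This gives
\begin{align*}
0\ge\EE\,H_x(hg_n\cdots g_1up)-H_x(p)
&\ge\frac1{2d}\,\EE\,\delta(g_n\cdots g_1y,h^{-1}x)-O(s+1)\\
&\ge\Omega\big(\sqrt n\,(s+1)\big)-O(s+1).
\end{align*}
These implicit constants do not depend on $n$, so we can fix an $n=n(d)$ for which this is a contradiction.
We conclude that $\zeta^{r^{n+1}}=O(\theta)$.

Set $\sigma=\kappa^n\nu$ and $\omega=\check\sigma\sigma$.
Summing the bound on $\zeta$ over $h$, with weights $\check\sigma(h)$, gives
\[ \omega\{g:H_x(gp)\le H_x(p)\}=O\big(\theta^{1/r^{n+1}}\big) \]
for every $p$.
Since $\|\omega\|=\|\sigma\|^2$, Lemma \ref{le:Uphill} completes the proof with $c_0=1/(4r^{n+1})$.
\end{proof}

We prove Theorem \ref{th:Main} in the following weighted form.
To recover the original statement, we choose a matrix for each map of $\maps$ and let $\mu$ be uniform on these matrices.
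Then $\beta(\mu)\le M/|\maps|$, and we apply \eqref{eq:IncNorm}.

\begin{theorem}\label{th:Weighted}
There exists $0<c\le1$, depending only on $d$, such that every measure $\mu$ on $\GL_d(\CC)$ with $|\mu|\le1$ satisfies
\[ \|\mu\|_{\PP^{d-1}(\CC)}=O(\beta(\mu)^c). \]
\end{theorem}
\begin{proof}
Since $c\le1$, it suffices to consider probability measures.
Rescaling matrices changes neither side, so we may assume that $\mu$ is supported on $\SL_d(\CC)$.
The measure $(\check\mu\mu)^{m-1}$ is symmetric and has norm $\|\mu\|^{2(m-1)}$.
We also have $\beta(\check\mu\mu)\le\beta(\mu)$.
By Lemma \ref{le:Escape}, it suffices to prove that
\begin{equation}\label{eq:Goal}
\|\mu\|_{\PP^{d-1}(\CC)}=O\big(\eta(\mu)^{c'}\big)
\end{equation}
for symmetric probability measures $\mu$ on $\SL_d(\CC)$, with some $c'=c'(d)>0$.

\parag{Moving to a number field.}
We need to bound $\langle T_\mu f,f'\rangle$ for nonnegative $f,f'$ with finite supports.
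Represent each point of these supports by a vector with one coordinate equal to one.
Consider the $\QQ$-algebra that is generated by
\begin{itemize}
\item the coordinates of these vectors and the entries of the matrices in the support of $\mu$,
\item the inverses of all nonzero $2\times2$ minors of pairs of these vectors,
\item the inverses of all nonzero determinants $\det(g_1,\ldots,g_m)$ with the $g_i$ in the support of $\mu$.
\end{itemize}
By the Nullstellensatz, this algebra has a homomorphism to a number field $K$.
Distinct points have distinct images, and every relation $gp=p'$ is preserved.
Thus, the norms of $f$ and $f'$ do not change and $\langle T_\mu f,f'\rangle$ does not decrease.
The image of $\mu$ is symmetric.
Every basis of $\Mat_d$ in the support remains a basis, so $\eta(\mu)$ does not increase.
We may therefore assume that $\mu$ is supported on $\SL_d(K)$ and take all norms on $\PP^{d-1}(K)$.

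\parag{Sorting into clusters.}
Set $\theta=\eta(\mu)^{1/2}$ and $\kappa_1=\mu$.
While $|\kappa_j|\ge\theta$, we define
\[ s_j=\inf\{t\ge0\ :\ \kappa_j(\ball(x,y,t))\ge\theta\text{ for some }x,y\in X\}. \]
We choose a ball $\ball(x_j,y_j,s_j+1)$ of $\kappa_j$-mass at least $\theta$.
Let $\nu_j$ be the restriction of $\kappa_j$ to this ball, and set $\kappa_{j+1}=\kappa_j-\nu_j$.
The process ends with a measure $\kappa_*$ of mass smaller than $\theta$.

Since $\nu_j\le\mu$ and $|\nu_j|\ge\theta$, we have $\eta(\nu_j/|\nu_j|)\le\theta$.
We also have $\eta(\kappa_j)\le\theta$.
By the definition of $s_j$, Lemma \ref{le:Cluster} applies to $\nu_j/|\nu_j|$ and $\kappa_j$.
It also applies to $\check\nu_j/|\nu_j|$ and $\check\kappa_j$, because $\mu$ is symmetric and inversion maps balls to balls of the same radius.
Taking the adjoint in the second case, we get that
\begin{equation}\label{eq:TwoSides}
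\|\kappa_j^n\nu_j\|=O(|\nu_j|\theta^{c_0})\qquad\text{and}\qquad\|\nu_j\kappa_j^n\|=O(|\nu_j|\theta^{c_0}).
\end{equation}

\parag{Combining the clusters.}
We sort the words of length $2n+1$ by the earliest cluster that they use and by the position of its first appearance.
This gives the identity
\[ \mu^{2n+1}=\kappa_*^{2n+1}+\sum_j\sum_{i=0}^{2n}\kappa_{j+1}^i\,\nu_j\,\kappa_j^{2n-i}. \]
In each term of the double sum, $\nu_j$ has at least $n$ factors on one of its sides.
Since $\kappa_{j+1}\le\kappa_j$ and $\|\kappa_j\|\le1$, the bounds \eqref{eq:TwoSides} show that this term has norm $O(|\nu_j|\theta^{c_0})$.
Since $\sum_j|\nu_j|\le1$, we conclude that
\[ \|\mu\|^{2n+1}=\|\mu^{2n+1}\|\le\theta+O(\theta^{c_0}). \]
This proves \eqref{eq:Goal}.
\end{proof}

\section{Growth in linear groups}\label{sec:Growth}

This last section contains the proofs of the additional results.
For Theorem \ref{th:Regular} we repeatedly remove concurrent families, as in the iterative process of \cite{SS}.
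We begin by restating the theorem.
\vspace{2mm}

\noindent{\bf Theorem \ref{th:Regular}.}
\emph{There exists $c=c(d)>0$ such that every finitely supported probability measure $\mu$ on $G=\GL_d(\CC)$ satisfies}
\[ \gamma(\mu)\le\|\mu\|_G=O(\gamma(\mu)^c). \]
\begin{proof}
Translating a measure does not change its norm.
A measure on a subgroup $P$ has the same norm on $\ell^2(P)$ and on $\ell^2(G)$.
The stabilizer of a complete flag is solvable, and hence amenable, so the norm of a measure on it equals the mass.
Restricting $\mu$ to a Borel coset thus gives the lower bound.

For the upper bound, choose $C\ge1$ and $c_1>0$ such that the bound of Theorem \ref{th:Weighted} is at most $C\beta(\mu)^{c_1}$ in each of the dimensions $2,\ldots,d$.
Let $\nu$ be a probability measure on the stabilizer $P$ of a flag that is not complete, with $\|\nu\|_G\ge a>0$.
The flag has consecutive spaces $V\subset V'$ with $\dim(V'/V)\ge2$, and $P$ acts on $\PP(V'/V)$.
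Set $\theta=(a/(2C))^{1/c_1}$.

As long as some subset of $P$ that is concurrent on $V'/V$ has remaining mass at least $\theta$, we remove that part of the measure.
By Lemma \ref{le:Herz} and Theorem \ref{th:Weighted}, what is left at the end has norm at most $C\theta^{c_1}=a/2$.
The removed parts have total mass at most one.
Hence one of them has norm at least $a/2$ after it is normalized to a probability measure.
This part has mass at least $\theta$, and a left translate of it is supported on the stabilizer of a strictly finer flag.

We start with the trivial flag and $a=\|\mu\|_G$, and repeat the above step.
After $d-1$ steps the flag is complete.
The final measure is a translate of the normalized restriction of $\mu$ to a subset of a Borel coset.
Multiplying the masses from the individual steps gives
\[ \gamma(\mu)\ge\left(\frac{\|\mu\|_G}{2^dC}\right)^{(d-1)/c_1}.\qedhere \]
\end{proof}

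\begin{proof}[Proof of Corollary \ref{co:Growth}]
Let $\mu$ be uniform on $\maps$.
By Theorem \ref{th:Regular}, we have $\|\mu\|_G^{-2}\ge\Lambda$ when $c$ is sufficiently small.
The energy bound follows from \eqref{eq:EnergyNorm}.
The function $T_\mu1_Y$ is supported on $\maps Y$ and has sum $|Y|$.
The Cauchy--Schwarz inequality gives $|Y|^2\le|\maps Y|\,\|\mu\|_G^2\,|Y|$, which is the second bound.
Iterating it from $Y=\{1\}$ gives the third.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:Inverse}]
Let $\maps$ consist of the $|B|^2$ M\"obius maps $x\mapsto b'+1/(x-b)$ with $b,b'\in B$.
Such a map sends $a+b$ to $a^{-1}+b'$ for every $a\in A$.
Thus, $\maps$ forms at least $|A||\maps|$ incidences with $(A+B)\times(A^{-1}+B)$.

At most $|B|$ of the graphs contain a given point $(x,y)\in\PP^1\times\PP^1$.
Indeed, when $x$ and $y$ are finite, $b$ determines $b'$.
When $x=\infty$ we must have $b'=y$, and when $y=\infty$ we must have $b=x$.
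Theorem \ref{th:Main} with $d=2$ and $M=|B|$ gives
\[ |A|=O\left(|A+B|^{1/2}\,|A^{-1}+B|^{1/2}\,|B|^{-c}\right), \]
and squaring completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AMS} H. Abels, G. A. Margulis, and G. A. Soifer, Semigroups containing proximal linear maps, \emph{Israel J. Math.} 91 (1995).
\bibitem{ABCP} G. Amirkhanyan, A. Bush, E. Croot, and C. Pryby, Sets of rich lines in general position, arXiv:1310.6707.
\bibitem{BB} O. Becker and E. Breuillard, Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks, preprint, 2025.
\bibitem{BC} E. Borenstein and E. Croot, On rich lines in grids, arXiv:0807.2420.
\bibitem{Bourgain} J. Bourgain, A modular Szemer\'edi--Trotter theorem for hyperbolas, \emph{C. R. Math.} 350 (2012).
\bibitem{BrTits} E. Breuillard, A strong Tits alternative, arXiv:0804.1395.
\bibitem{BrGap} E. Breuillard, A height gap theorem for finite subsets of $\GL_d(\overline{\QQ})$ and nonamenable subgroups, \emph{Ann. of Math.} 174 (2011).
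\bibitem{BGT} E. Breuillard, B. Green, and T. Tao, Approximate subgroups of linear groups, \emph{Geom. Funct. Anal.} 21 (2011).
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{BT} F. Bruhat and J. Tits, Sch\'emas en groupes et immeubles des groupes classiques sur un corps local, \emph{Bull. Soc. Math. France} 112 (1984).
\bibitem{DS} T. Delzant and M. Steenbock, Product set growth in groups and hyperbolic geometry, \emph{J. Topol.} 13 (2020).
\bibitem{Elekes97} G. Elekes, On linear combinatorics I, \emph{Combinatorica} 17 (1997).
\bibitem{Elekes02} G. Elekes, Sums versus products in number theory, algebra and Erd\H os geometry, in \emph{Paul Erd\H os and his Mathematics II}, 2002.
\bibitem{EK} G. Elekes and Z. Kir\'aly, On the combinatorics of projective mappings, \emph{J. Algebraic Combin.} 14 (2001).
\bibitem{ENR} G. Elekes, M. B. Nathanson, and I. Z. Ruzsa, Convexity and sumsets, \emph{J. Number Theory} 83 (2000).
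\bibitem{Erdos} P. Erd\H os, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.} 2 (1964).
\bibitem{EMO} A. Eskin, S. Mozes, and H. Oh, On uniform exponential growth for linear groups, \emph{Invent. Math.} 160 (2005).
\bibitem{GI} O. Goldman and N. Iwahori, The space of $\mathfrak p$-adic norms, \emph{Acta Math.} 109 (1963).
\bibitem{Kesten} H. Kesten, Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959).
\bibitem{Murphy} B. Murphy, Upper and lower bounds for rich lines in grids, arXiv:1709.10438.
\bibitem{MurphyAction} B. Murphy, Group action combinatorics, preprint, 2019.
\bibitem{PRRW} G. Petridis, O. Roche-Newton, M. Rudnev, and A. Warren, An energy bound in the affine group, \emph{Int. Math. Res. Not.} (2022).
\bibitem{PS} L. Pyber and E. Szab\'o, Growth in finite simple groups of Lie type, \emph{J. Amer. Math. Soc.} 29 (2016).
\bibitem{RS} M. Rudnev and I. D. Shkredov, On the growth rate in $\SL_2(\mathbb F_p)$, the affine group and sum-product type implications, \emph{Mathematika} 68 (2022).
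\bibitem{Safin} S. R. Safin, Powers of sets in free groups, \emph{Sb. Math.} 202 (2011).
\bibitem{SS} A. Sheffer and O. Silier, A structural Szemer\'edi--Trotter theorem for Cartesian products, arXiv:2110.09692.
\bibitem{Shkredov} I. D. Shkredov, Modular hyperbolas and bilinear forms of Kloosterman sums, \emph{J. Number Theory} 220 (2021).
\bibitem{SolTar} J. Solymosi and G. Tardos, On the number of $k$-rich transformations, \emph{Proc. 23rd Symposium on Computational Geometry}, 2007.
\bibitem{Sturm} K.-T. Sturm, Probability measures on metric spaces of nonpositive curvature, \emph{Contemp. Math.} 338 (2003).
\bibitem{ST} E. Szemer\'edi and W. T. Trotter, Extremal problems in discrete geometry, \emph{Combinatorica} 3 (1983).
\bibitem{Wehrfritz} B. A. F. Wehrfritz, \emph{Infinite Linear Groups}, Springer, 1973.
\end{thebibliography}

\end{document}
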